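\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fu}{\mathfrak u}
\newcommand{\dev}{\mathfrak d}
\newcommand{\C}{\mathbb C}

\title{On pinching of symmetric spaces under the normalized Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent {\bf Abstract} \ We study the normalized Ricci flow from a complete metric whose curvature tensor is pointwise close to that of an irreducible symmetric space $S$ of noncompact type. The pinching constant depends only on the dimension, and nothing is assumed about decay, diameter, injectivity radius or topology. Unless $S$ is real or complex hyperbolic, the flow converges exponentially fast to an Einstein metric. The limit is locally isometric to $S$ if the rank of $S$ is at least three. On manifolds of finite volume the same holds for the Cayley plane, and in rank two when $\dim S>6$. In particular, these geometries have no analogue of the Gromov--Thurston manifolds.

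\section{Introduction}

If the curvature of a closed manifold is everywhere close to that of the round sphere, then the Ricci flow deforms it to a space form, and the required closeness depends only on the dimension \cite{Hu}. One would like to have such a theorem for models of negative curvature. Does the flow from a sufficiently pinched metric find an Einstein metric, when none is known to exist beforehand? Is the limit locally isometric to the model?

The known results need a global hypothesis. On closed manifolds, the constants of Min-Oo \cite{MO} and Ye \cite{Ye} depend on the diameter or the volume, and Hamenst\"adt and J\"ackel \cite{HJ} require an integral of the error to be small. On $\mathbb H^n$, Li and Yin \cite{LY} assume that the error decays at infinity; see \cite{SSS,QSW,Ba} for extensions. For the hyperbolic model some such hypothesis is necessary. Gromov and Thurston \cite{GT} found arbitrarily pinched closed manifolds with no hyperbolic metric, and Farrell and Ontaneda \cite{FO} found arbitrarily pinched metrics whose flow does not converge to a negatively curved Einstein metric.

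In this paper, we show that for most symmetric models no global hypothesis is needed. Let $(S,g_S)$ be an $n$-dimensional symmetric space of noncompact type, with its factors scaled so that $\Ric=-(n-1)g_S$. Throughout, an \emph{Einstein} metric has this Einstein constant, so it is a fixed point of the normalized Ricci flow
\begin{equation}\label{eqn:NRF}
\frac{\partial g_{ij}}{\partial t}=-2\big(R_{ij}+(n-1)g_{ij}\big).
\end{equation}
Let $R_0$ be the curvature tensor of $S$ at a point $o$. A metric $g$ on a connected $n$-manifold $M$ is called \emph{$\varepsilon$-pinched to $S$} if for every $p\in M$ there is a linear isometry $x:T_oS\to T_pM$ with
\begin{equation}
\abs{x^*\Rm_g-R_0}\le\varepsilon .
\end{equation}
No derivative of the curvature enters this condition. Our first result is

\begin{thm}\label{thm:first}
Suppose that $S$ has no real or complex hyperbolic factor. There are $\varepsilon_0,c,C>0$, depending only on $n$, with the following property. If $(M,g)$ is complete and $\varepsilon$-pinched to $S$ with $\varepsilon\le\varepsilon_0$, then the flow \eqref{eqn:NRF} starting from $g$ exists for all time and satisfies
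\[
\sup_M\abs{R_{ij}+(n-1)g_{ij}}(t)\le C\varepsilon e^{-ct}.
\]
It converges smoothly to a complete Einstein metric $g_\infty$ with $\abs{g_\infty-g}_g\le C\varepsilon$.
\end{thm}

The closest earlier result is that of Bamler \cite{Ba}. For the same spaces $S$, he proved convergence when $M$ is already a quotient of $S$ and $g$ is uniformly close to the locally symmetric metric. We use his linear estimate, but we apply it in local charts to $R_{ij}+(n-1)g_{ij}$, following the scheme of \cite{Ye,LY}. No background metric is then needed.

The price is that the limit has to be identified, and this is the main part of the paper. It leads to the following pinching theorems.

\begin{thm}\label{thm:second}
Suppose that every irreducible factor of $S$ has rank at least $3$. Then $\varepsilon_0(n)$ can be chosen so that $g_\infty$ is locally isometric to $S$. Thus every complete manifold which is $\varepsilon$-pinched to $S$, $\varepsilon\le \varepsilon_0$, is $(1+C\varepsilon)$-bi-Lipschitz diffeomorphic to a quotient of $S$.
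\end{thm}

\begin{thm}\label{thm:third}
Suppose that every irreducible factor of $S$ either is the Cayley hyperbolic plane, or has rank at least $2$ and dimension greater than $6$. Then the conclusion of Theorem \ref{thm:second} holds for all complete $M$ of finite volume, again with constants depending only on $n$.
\end{thm}

For example, by Margulis' theorem, a closed manifold whose curvature is pointwise $\varepsilon_0(n)$-close to that of $SL(m,\mathbb R)/SO(m)$, $m\ge4$, is diffeomorphic to an arithmetic quotient of that space. Note that in higher rank a pinched metric may have some positive sectional curvature, so even the asphericity of $M$ is not clear in advance.

A comparison theorem of this kind was proved by Min-Oo and Ruh \cite{MR}, for closed manifolds with an almost flat Cartan connection and with a constant that depends on the diameter. The use of a Cartan connection, and of a vanishing theorem in degree two, comes from their work. Here we first pass to the Einstein metric $g_\infty$ and then linearize. We show that the Einstein equation forces the linearized curvature to generate an admissible representation of the isometry group of $S$. In general this representation is only bounded, and we rule it out by adapting an argument of Borel--Wallach and Zuckerman \cite{BW,Zu}. In finite volume it is unitary, and we use the classification of Vogan and Zuckerman \cite{VZ}.

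The hypotheses are close to optimal. Theorem \ref{thm:first} fails for each real and complex hyperbolic space of dimension $n\ge3$. So among irreducible models of dimension $n\geq 3$ it gives the exact list for which convergence holds. Theorem \ref{thm:second} fails in rank two, for instance for $SL(3,\mathbb H)/Sp(3)$, although Theorem \ref{thm:third} holds for that space. We do not know whether Theorem \ref{thm:third} holds for the quaternionic hyperbolic spaces, for $SL(3,\mathbb R)/SO(3)$ or for $Sp(4,\mathbb R)/U(2)$. For these we obtain the Einstein metric, but our vanishing theorem does not apply.

The paper is arranged as follows. Section \ref{section:basic} collects facts about metrics that are locally close to $S$. Section \ref{section:estimate} contains the estimates for the flow, and Section \ref{section:liouville} a Liouville theorem for the linearized Einstein equation. The three theorems are proved in Section \ref{section:proof}. The counterexamples are given in the appendix.

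\section{Basic facts on symmetric spaces}\label{section:basic}

There are finitely many spaces $S$ in each dimension, so it is enough to find constants depending on $S$. Write $S=G/K$, where $G$ is the identity component of the isometry group. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with $\fp=T_oS$ and $\fk\subset\fo(\fp)$. The endomorphisms $R_0(X,Y)=-[X,Y]$ span $\fk$, and $\fk$ is the annihilator of $R_0$ in $\fo(\fp)$. Let $\fk^\perp$ be the orthogonal complement of $\fk$ in $\fo(\fp)$. Let $\mathcal N$ be the orthogonal complement of $\fo(\fp)\cdot R_0$ in the space of algebraic curvature tensors.

\begin{lem}\label{lem:algebra}
Suppose that $W\in\mathcal N$ has zero Ricci contraction and that
\[
R_0(X,Y)\cdot W+W(X,Y)\cdot R_0=0\qquad\text{for all }X,Y\in\fp .
\]
Then $W=0$.
\end{lem}

\begin{proof}
The first term lies in $\mathcal N$ and the second in $\fo(\fp)\cdot R_0$, so both vanish. Hence $W$ is $\fk$-invariant and takes values in $\fk$, and therefore $W(X,Y)\cdot W=0$. By Cartan's construction, $W$ is the curvature tensor of a symmetric space. This space is Ricci-flat, hence flat.
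\end{proof}

By a frame of $(M,g)$ we mean a linear isometry $x:\fp\to T_pM$. Set
\[
\dev(g)=\sup_{p\in M}\Big(\min_x\abs{x^*\Rm-R_0}+\abs{\nabla\Rm}(p)\Big).
\]
Suppose that $\dev(g)$ is small. The frames which realize the minimum form a principal bundle $P$. Its group is the stabilizer of $R_0$, which is compact with Lie algebra $\fk$. On $P$ the function $W(x)=x^*\Rm-R_0$ takes values in $\mathcal N$.

Let $\theta$ be the soldering form on $P$, and split the Levi-Civita form as $\omega+\xi$ according to $\fk\oplus\fk^\perp$. Then $\omega$ is a connection on $P$, the form $\xi$ is a tensor, and $\eta=\theta+\omega$ is a $\fg$-valued parallelism of $P$. The structure equations and the Ricci identity give
\begin{align}
d\eta+\tfrac12[\eta,\eta]&=-\xi\wedge\theta+W_{\fk}-\tfrac12[\xi,\xi]_{\fk},\label{eqn:cartan}\\
\nabla\Rm&=\nabla^{\omega}W+\xi\cdot(R_0+W),\label{eqn:nablaR}\\
\nabla^2_{X,Y}\Rm-\nabla^2_{Y,X}\Rm&=R_0(X,Y)\cdot W+W(X,Y)\cdot R_0+W(X,Y)\cdot W.\label{eqn:ricciid}
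\end{align}
If $g$ is Einstein, then $W$ has zero Ricci contraction. As $W$ is small, Lemma \ref{lem:algebra} and \eqref{eqn:ricciid} then give
\begin{equation}\label{eqn:W}
\abs W\le C\abs{\nabla^2\Rm}.
\end{equation}

For a frame $x$ at $p$, define $\Phi_x=\exp_p\circ\, x\circ\exp_o^{-1}:S\to M$. Using these maps as charts avoids any assumption on the injectivity radius. Let $B_r$ be the ball of radius $r$ about $o$.

\begin{lem}\label{lem:chart}
Let $g$ be complete, with $\abs{\nabla^i\Rm}\le C_i$ for all $i\geq 0$. For all $r$ and $l$,
\[
\norm{\Phi_x^*g-g_S}_{C^l(B_r)}\le C\Big(\abs{x^*\Rm-R_0}+\sum_{i=1}^{l+1}\sup_{\Phi_x(B_r)}\abs{\nabla^i\Rm}\Big),
\]
where $C$ depends on $r$, $l$ and the $C_i$. In particular, if $\dev(g)\to0$ with the $C_i$ fixed, then $\Phi_x^*g\to g_S$ in $C^\infty_{loc}(S)$, uniformly in $x\in P$.
\end{lem}

\begin{proof}
For $X\in\fp$, let $R(X)$ and $(\nabla R)(X)$ be the components of $\Rm$ and $\nabla \Rm$ at $\exp_p(xX)$ in the radially parallel frame. The coframe and the connection form of this frame solve linear ODEs along rays, so they are bounded in $C^l(B_r)$ in terms of the $C_i$. Since
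\[
R(X)-R_0=x^*\Rm-R_0+\int_0^1(\nabla_XR)(sX)\,ds ,
\]
the $C^l$ norm of $R(\cdot)-R_0$ obeys the stated bound. The metrics $\Phi_x^*g$ and $g_S$ are obtained by solving the Jacobi equations with coefficients $R(sX)$ and $R_0$. This proves the estimate. For the last statement, interpolation shows that $\sup\abs{\nabla^i\Rm}\to0$ for every $i\ge1$.
\end{proof}

Let $L=\nabla^*\nabla-2\mathring R$ be the Einstein operator on symmetric two tensors, with the sign convention $\mathring Rg=\Ric$. The next statement is the exponential $L^1$ decay of the heat kernel of $L$, which is established in Sections 4--6 of \cite{Ba} for the proof of Theorem 1.1 there.

\begin{thm}[Bamler]\label{thm:bamler}
Suppose that $S$ has no real or complex hyperbolic factor. There are $C_0,c_0>0$ such that every bounded solution of $\partial_tk=-Lk$ on $S\times[0,T]$ satisfies
\[
\sup_S\abs{k(T)}\le C_0e^{-c_0T}\sup_S\abs{k(0)}.
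\]
\end{thm}

From now until the appendix, $S$ has no real or complex hyperbolic factor.

\section{Pointwise estimate of $\abs{R_{ij}+(n-1)g_{ij}}$}\label{section:estimate}

Let $g$ be complete and $\varepsilon$-pinched to $S$ with $\varepsilon\le1$, and put $\Lambda=2\abs{R_0}+2$. By Shi \cite{Shi}, there is $\tau=\tau(S)>0$ such that the flow exists on $[0,2\tau]$ with $\abs\Rm\le\Lambda$. It can be continued as long as this bound holds, and then $\abs{\nabla^i\Rm}\le C_i$ for $t\ge\tau$. In this section we consider only such time intervals.

The tensor $E_{ij}=R_{ij}+(n-1)g_{ij}$ satisfies
\begin{equation}\label{eqn:E}
\partial_tE=\Delta E+2\mathring RE-2E\circ E .
\end{equation}
We regard this as a linear equation for $E$ with bounded coefficients. The maximum principle and the interior estimates, applied in exponential charts, give
\begin{align}
\sup\abs{E(t)}&\le e^{C(t-s)}\sup\abs{E(s)} &&(0\le s\le t),\label{eqn:growth}\\
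\sup\abs{\nabla^lE(t)}&\le C_l\sup\abs{E(t-\tau)} &&(t\ge2\tau).\label{eqn:interior}
\end{align}
The estimates we need are the following two lemmas.

\begin{lem}\label{lem:short}
For every $\delta>0$ there is $\varepsilon>0$ such that, if $g(0)$ is $\varepsilon$-pinched to $S$, then $\dev(g(t))\le\delta$ for $t\in[\tau,2\tau]$.
\end{lem}

\begin{lem}\label{lem:half}
There are $\delta_1\in(0,1)$ and $T>0$, depending only on $S$, with the following property. If $s\ge\tau$ and $\dev(g(t))\le\delta_1$ for $t\in[s,s+T]$, then
\[
\sup\abs{E(s+T)}\le\tfrac12\sup\abs{E(s)}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:short}]
Suppose that the bound fails at points $p_j$ and times $t_j\in[\tau,2\tau]$, for flows $g_j$ with $\varepsilon_j\to0$. Pull the flows back to a ball of fixed small radius by the exponential map of $g_j(t_j)$ at $p_j$. A subsequence of $g_j(t_j)$ converges smoothly to a metric $\bar g$. By \eqref{eqn:growth}, $\abs{g_j(0)-g_j(t_j)}\le C\varepsilon_j$.

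The lifted metrics $g_j(0)$ are therefore noncollapsed, and they have bounded curvature. In harmonic coordinates near the center they are bounded in $W^{2,q}$ for all $q<\infty$, and a subsequence converges in $C^{1,\alpha}$ to a metric $g_*$. In these coordinates
\[
g^{ab}\partial_a\partial_bg_{kl}=-2R_{kl}+Q(g,\partial g).
\]
The right hand side converges uniformly, because $E_j(0)\to0$. Hence $g_j(0)\to g_*$ strongly in $W^{2,q}_{loc}$. It follows that $g_*$ is a smooth Einstein metric whose curvature tensor equals $R_0$ in a suitable frame at every point.

We now use an observation of Tricerri and Vanhecke \cite{TV}. Every Einstein metric satisfies
\[
\tfrac12\Delta\abs\Rm^2=\abs{\nabla\Rm}^2+\psi(\Rm),
\]
where $\psi$ is a universal $O(n)$-invariant polynomial. Applied to $g_S$, this gives $\psi(R_0)=0$. Applied to $g_*$, it then gives $\nabla\Rm=0$. The metrics $g_*$ and $\bar g$ are isometric near the center, since $g_j(0)$ and $g_j(t_j)$ have the same limit as metric spaces. This contradicts the choice of $(p_j,t_j)$.
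\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:half}]
Choose $T$ with $C_0e^{-c_0T}\le\frac14$. Suppose that the lemma fails for a sequence of flows with $\dev\to0$ on $[s_j,s_j+T]$. Then $e_j=\sup\abs{E_j(s_j)}$ is positive by \eqref{eqn:growth}, and there are points $p_j$ with $\abs{E_j}(p_j,s_j+T)>e_j/2$. Let $\Phi_j$ be the chart of $g_j(s_j)$ given by a frame in $P$ at $p_j$.

We have $\abs{E_j}\le C\dev\to0$, and the derivatives of $E_j$ tend to zero by interpolation. By Lemma \ref{lem:chart}, the flows $\Phi_j^*g_j(s_j+t)$ therefore converge to the static flow $g_S$, smoothly on compact subsets of $S\times[0,T]$. The tensors
\[
k_j(t)=e_j^{-1}\Phi_j^*E_j(s_j+t)
\]
are bounded by $e^{Ct}$. By \eqref{eqn:E} and the interior estimates, a subsequence converges locally smoothly on $S\times(0,T]$ to a solution of $\partial_tk=-Lk$. This solution satisfies $\abs{k(t)}\le e^{Ct}$ and $\abs k(o,T)\ge\frac12$. Apply Theorem \ref{thm:bamler} on $[t,T]$ and let $t\to0$. We get $\abs{k(T)}\le\frac14$, a contradiction.
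\end{proof}

\section{A Liouville theorem for the linearized Einstein equation}\label{section:liouville}

An \emph{infinitesimal Einstein deformation} is a smooth symmetric two tensor $h$ on $S$ in the kernel of the linearization of $\Ric+(n-1)g$. Let $D$ be the linearization of $g\mapsto\nabla\Rm_g$ at $g_S$. Since $\nabla\Rm=0$ on $S$, the operator $D$ annihilates the Lie derivatives $\mathcal L_Yg_S$. We want to show that $Dh$ vanishes whenever it is bounded with all its derivatives. The difficulty is that $h$ itself may grow exponentially, so Theorem \ref{thm:bamler} does not apply to it.

We view tensors on $S$ as $K$-equivariant functions on $G$, and we allow complex values. Covariant derivatives become derivatives along left invariant vector fields. Let $\mathcal B$ be the $(\fg,K)$-module of right $K$-finite smooth functions on $G$ which are bounded together with all such derivatives. We say that a tensor is \emph{in} a submodule $V\subset\mathcal B$ if its components are. The center $Z(\fg)$ of the enveloping algebra acts on tensors componentwise, and it commutes with all $G$-invariant differential operators.

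The bundle $G\times_K\fg$ over $S$ has the flat connection $\mathbf d=\nabla+[\theta,\cdot\,]$. The cohomology of the complex of $\fg$-valued forms in $V$ is the relative Lie algebra cohomology $H^*(\fg,K;V\otimes\fg)$; see \cite{BW}. A \emph{Harish-Chandra module} is an admissible $(\fg,K)$-module of finite length. We call it \emph{bounded} if its $K$-finite matrix coefficients are bounded on $G$. This property passes to subquotients. Let $\mathcal I\subset Z(\fg)$ be the annihilator of the adjoint representation. It has finite codimension.

\begin{prop}\label{prop:liouville}
Let $h$ be an infinitesimal Einstein deformation with $Dh$ in $\mathcal B$, and let $V(h)\subset\mathcal B$ be the submodule generated by the components of $Dh$.
\begin{enumerate}
\item[(a)] $V(h)$ is annihilated by $\mathcal I$ and is a bounded Harish-Chandra module.
\item[(b)] If $H^2(\fg,K;V(h)\otimes\fg)=0$, then $Dh=0$.
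\end{enumerate}
\end{prop}

The proof needs two lemmas. For a $\fg$-valued one form $\alpha$ with $\fp$-part $\alpha_\fp$, write
\[
\operatorname{sym}\alpha\,(X,Y)=\langle\alpha_\fp(X),Y\rangle+\langle X,\alpha_\fp(Y)\rangle .
\]

\begin{lem}\label{lem:cocycle}
There is an invariant differential operator $A$, from symmetric two tensors to $\fg$-valued one forms, with $\operatorname{sym}Ah=h$. If $h$ is as in Proposition \ref{prop:liouville}, then $\mathbf dAh$ is in $V(h)$.
\end{lem}

\begin{proof}
Regard $G$ as a bundle of frames of $S$, and let $g_s=g_S+sh$ on a relatively compact open set. Let $b_s$ be the positive $g_S$-symmetric endomorphism which takes frames of $g_S$ to frames of $g_s$. For $x\in G$ and small $s$ there is a unique small $\zeta\in\fk^\perp$ such that $\iota_s(x)=b_s\,x\,e^{\zeta}$ lies in the bundle $P$ of $g_s$. The map $\iota_s$ is $K$-equivariant, and $\iota_0^*\eta$ is the Maurer--Cartan form. Define
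\[
Ah=\frac d{ds}\Big|_{s=0}\iota_s^*\eta .
\]
This form is horizontal and equivariant, and it depends linearly and invariantly on a finite jet of $h$. Differentiating $g_s=\langle\iota_s^*\theta,\iota_s^*\theta\rangle$ gives $\operatorname{sym}Ah=h$.

Both $W$ and $\xi$ vanish at $s=0$. Let $W'$ and $\xi'$ be their derivatives there. By \eqref{eqn:cartan} and \eqref{eqn:nablaR},
\[
\mathbf dAh=-\xi'\wedge\theta+W'_\fk,\qquad Dh=\nabla W'+\xi'\cdot R_0 .
\]
The term $\nabla W'$ takes values in $\mathcal N$, and $\zeta\mapsto\zeta\cdot R_0$ is injective on $\fk^\perp$. So $\xi'$ is a fixed linear function of $Dh$. If $h$ is an infinitesimal Einstein deformation, then $W'$ has zero Ricci contraction. By Lemma \ref{lem:algebra} and the derivative of \eqref{eqn:ricciid}, $W'$ is then a fixed linear function of $\nabla Dh$.
\end{proof}

\begin{lem}\label{lem:exact}
Let $h$ be an infinitesimal Einstein deformation. If $\mathbf dAh=\mathbf d\alpha$ for some $\alpha$ in $\mathcal B$, then $Dh=0$.
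\end{lem}

\begin{proof}
Since $S$ is contractible, $Ah-\alpha=\mathbf d\sigma$ for a section $\sigma$. We have $\operatorname{sym}\mathbf d\sigma=\mathcal L_{\sigma_\fp}g_S$, because the $\fk$-part of $\sigma$ contributes a skew term. Hence $k=\operatorname{sym}\alpha$ is an infinitesimal Einstein deformation in $\mathcal B$, and $Dk=Dh$.

The linearized equation reads $Lk=\mathcal L_{\beta(k)}g_S$, where $\beta(k)=-\operatorname{div}k+\frac12\nabla\operatorname{tr}k$. Lie derivatives solve this equation too, and $\beta(\mathcal L_Yg_S)=(\nabla^*\nabla+n-1)Y$. By Kato's inequality, the heat semigroup of $\nabla^*\nabla+n-1$ decays exponentially in the supremum norm. So we can solve
\[
(\nabla^*\nabla+n-1)Y=\beta(k)
\]
with $Y$ bounded, and $Y$ is in $\mathcal B$ by elliptic estimates. Then $k-\mathcal L_Yg_S$ is a bounded element of the kernel of $L$. It vanishes by Theorem \ref{thm:bamler}, and therefore $Dk=0$.
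\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liouville}]
Part (b) follows at once from Lemmas \ref{lem:cocycle} and \ref{lem:exact}.

For (a), recall that $H^2(\fg,K;\mathcal B\otimes\fg)=\operatorname{Ext}^2_{\fg,K}(\fg_\C^*,\mathcal B)$, and that the actions of $Z(\fg)$ on this group through the two variables agree (Wigner's lemma, \cite[I.4]{BW}). As $\fg^*\cong\fg$, the ideal $\mathcal I$ acts by zero. Let $z\in\mathcal I$. Then $zh$ is an infinitesimal Einstein deformation, and $\mathbf dA(zh)=z\,\mathbf dAh$ has a primitive in $\mathcal B$. Lemma \ref{lem:exact} gives
\[
z\,Dh=D(zh)=0 .
\]
Thus $V(h)$ is finitely generated and annihilated by $\mathcal I$. By Harish-Chandra's theorem it is admissible of finite length, and its elements are real analytic.

Consider the functionals $v\mapsto\int_K\varphi(k)v(yk)\,dk$, where $y\in G$ and $\varphi$ is a $K$-finite function on $K$. They are $K$-finite and they separate the points of each $K$-isotypic component. By admissibility they span the contragredient of $V(h)$. The corresponding matrix coefficients are $\gamma\mapsto\int_K\varphi(k)v(yk\gamma)\,dk$, as one sees by comparing Taylor series at the identity. These functions are bounded.
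\end{proof}

It remains to find out when the cohomology vanishes.

\begin{prop}\label{prop:vanish}
Let $V$ be a Harish-Chandra module. Then $H^q(\fg,K;V\otimes\fg)=0$ for $q\le2$ in each of the following cases:
\begin{enumerate}
\item[(a)] $S$ is as in Theorem \ref{thm:second} and $V$ is bounded;
\item[(b)] $S$ is as in Theorem \ref{thm:third} and $V$ is unitary.
\end{enumerate}
\end{prop}

\begin{proof}
By the long exact sequence we may assume that $V$ is irreducible. It is then a tensor product of bounded, respectively unitary, modules for the simple factors of $G$. Each irreducible summand of $\fg_\C$ is a nontrivial representation of one factor. By the K\"unneth formula we may therefore assume that $G$ is simple.

\medskip
(a) We prove a more general statement. Let $r$ be the rank of $S$, and let $F$ be a nontrivial irreducible finite dimensional representation, with highest weight $\lambda$. Then
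\begin{equation}\label{eqn:belowrank}
H^q(\fg,K;V\otimes F^*)=0\quad\text{for all bounded Harish-Chandra modules $V$ and all }q<r .
\end{equation}
The argument is that of \cite[V.3]{BW} and \cite{Zu}. There the matrix coefficients tend to zero at infinity. Here the nontriviality of $F$ takes the place of this decay.

We use induction on $q$, and at each step it suffices to treat an irreducible $V$. By the Langlands classification \cite[IV.4]{BW}, $V$ is the unique irreducible submodule of a normalized induced module
\[
I=\operatorname{Ind}_{\bar Q}^G(\sigma\otimes e^\nu).
\]
Here $\bar Q$ is opposite to a standard parabolic subgroup $Q=M_QA_QN_Q$, possibly equal to $G$. The representation $\sigma$ of $M_Q$ is irreducible and tempered, and $\operatorname{Re}\nu$ is strictly dominant for $Q$. Let $\rho$ be half the sum of the positive roots. Along rays in the positive chamber of $\fa_Q$, some matrix coefficient of $V$ is asymptotic to a nonzero multiple of $e^{\nu-\rho}$. Since $V$ is bounded,
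\begin{equation}\label{eqn:nu}
\operatorname{Re}\nu(Z)\le\rho(Z)\qquad\text{for all dominant }Z\in\fa_Q .
\end{equation}

We claim that $I$ is bounded. Extend $\nu$ by zero to a maximal abelian subspace $\fa\supset\fa_Q$ of $\fp$. If $Z\in\fa$ is dominant, then its projection $Z'$ to $\fa_Q$ is dominant, and $Z'$ is an average of Weyl conjugates of $Z$. Hence $\operatorname{Re}\nu(Z)\le\rho(Z')\le\rho(Z)$. This says that $\operatorname{Re}\nu$ lies in the convex hull of the Weyl orbit of $\rho|_\fa$, so the spherical function $\varphi_{\operatorname{Re}\nu}$ is bounded \cite{HeJ}. As $\sigma$ is tempered, every matrix coefficient of $I$ is dominated by a multiple of $\varphi_{\operatorname{Re}\nu}$. The claim follows.

Next suppose that $H^q(\fg,K;I\otimes F^*)\ne0$. By Shapiro's lemma and Kostant's theorem \cite[III.3.3]{BW}, there is an element $w$ of the Weyl group of $\fg_\C$ such that
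\[
\nu=w(\lambda+\rho)|_{\fa_Q},
\]
and such that $\sigma$, tensored with a finite dimensional module, has nonzero cohomology in degree $q-\ell(w)$. Tempered modules have no such cohomology below the real rank \cite[III.4.4, III.5.1]{BW}. Therefore
\[
q-\ell(w)\ge r-\dim\fa_Q .
\]
The space $\fa_Q$ is spanned by $\dim\fa_Q$ fundamental coweights $Z_i$ of the restricted root system. We have $\lambda(Z_i)>0$, because this number is the largest eigenvalue of the nonzero traceless operator $Z_i$ on $F$. If $w$ fixed $Z_i$, we would get $\nu(Z_i)=\lambda(Z_i)+\rho(Z_i)$, contrary to \eqref{eqn:nu}. So $w$ moves every $Z_i$. A simple root of $\fg_\C$ restricts either to zero or to a simple restricted root, so a simple reflection moves at most one $Z_i$. Thus $\ell(w)\ge\dim\fa_Q$, and $q\ge r$.

For $q<r$, the outer terms of the exact sequence
\[
H^{q-1}(\fg,K;(I/V)\otimes F^*)\to H^q(\fg,K;V\otimes F^*)\to H^q(\fg,K;I\otimes F^*)
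\]
therefore vanish, the first by induction. This proves \eqref{eqn:belowrank}.

\medskip
(b) Let $F$ be an irreducible summand of $\fg_\C$, and suppose that $H^*(\fg,K;V\otimes F)\ne0$. Note that $F$ is self-dual. By \cite[Theorems 5.5 and 5.6]{VZ}, there is a parabolic subalgebra $\mathfrak l\oplus\fu\subset\fg_\C$, stable under the Cartan involution, with two properties. The space $F^\fu$ of invariants is a line, and the cohomology vanishes in degrees less than $N=\dim(\fu\cap\fp_\C)$. We must show that $N\ge3$.

The line $F^\fu$ is the root space $\fg_\beta$ of the highest root $\beta$ of $F$. The roots of $\mathfrak l$ are orthogonal to $\beta$, so $\fu$ contains the positive eigenspaces of the coroot $H=\beta^\vee$. These are $\fg_\beta$, with eigenvalue $2$, and a space $\fg_1$ of dimension $2h^\vee-4$, with eigenvalue $1$. Here $h^\vee$ is the dual Coxeter number of the simple algebra $F$.

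If $\fg$ is a complex Lie algebra, the Cartan involution exchanges the two factors of $\fg_\C$. Then $N\ge2h^\vee-3\ge3$, since $\fg\ne\mathfrak{sl}(2,\C)$. Otherwise $F=\fg_\C$, and $\fg_\beta$ lies either in $\fp_\C$ or in $\fk_\C$.

Suppose that $\fg_\beta\subset\fp_\C$. The bracket $\fg_1\times\fg_1\to\fg_\beta$ is a symplectic form, for which $\fg_1\cap\fk_\C$ and $\fg_1\cap\fp_\C$ are both isotropic. So they have equal dimension, and $N\ge h^\vee-1$. This is at least $3$ unless $\fg_\C$ has type $A_1$, $A_2$ or $C_2$. All noncompact real forms of these are excluded in Theorem \ref{thm:third}.

Suppose that $\fg_\beta\subset\fk_\C$. Then $\beta$ is a long root of a simple ideal $\fk_1\subset\fk_\C$, and the eigenvalues of $H$ on $\fp_\C$ lie in $\{0,\pm1\}$. The trace of $(\operatorname{ad}H)^2$ is $4h^\vee$ on $\fg_\C$ and $4h^\vee(\fk_1)$ on $\fk_\C$. Hence
\[
N\ge2m,\qquad m=h^\vee-h^\vee(\fk_1).
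\]
The condition on the eigenvalues excludes $\fg=\mathfrak{sp}(2p,\mathbb R)$, and it excludes the block $\fk_1=\mathfrak{so}(3,\C)$ when $\fg=\mathfrak{so}(3,q)$. For the other cases Cartan's list gives
\[
\begin{array}{c|c|c|c|c|c}
\fg&\mathfrak{su}(p,q),\ \mathfrak{so}(p,q),\ \mathfrak{sp}(p,q)&\mathfrak{sl}(p,\mathbb R),\ p\ge4&\mathfrak{su}^*(2p)&\mathfrak{so}^*(2p)&\text{exceptional}\\ \hline
m&p\text{ or }q&2&p-1&p-2&\ge2
\end{array}
\]
Since $\mathfrak{su}^*(4)\cong\mathfrak{so}(5,1)$ and $\mathfrak{so}^*(6)\cong\mathfrak{su}(3,1)$, the value $m=1$ occurs in this table only for the real, complex and quaternionic hyperbolic spaces. Thus $N\ge4$ in our situation.
\end{proof}

\section{Proof of the theorems}\label{section:proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Fix $\delta\in(0,\delta_1]$. By Lemma \ref{lem:short}, if $\varepsilon$ is small, then $\dev(g(t))\le\delta/2$ on $[\tau,2\tau]$. Let $[\tau,T^*)$ be the maximal interval on which the flow exists with $\dev(g(t))<\delta$. There $\abs\Rm\le\Lambda$. Lemma \ref{lem:half} and \eqref{eqn:growth} give
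\[
\sup\abs{E(t)}\le C\varepsilon\,2^{-t/T}\qquad(0\le t<T^*).
\]
By \eqref{eqn:interior}, each $\nabla^lE$ obeys a bound of the same form for $t\ge2\tau$. The time derivatives of $g$, $\Rm$ and $\nabla\Rm$ are bounded by $C\sum_{l\le3}\abs{\nabla^lE}$. Integrating in time, we find
\[
\dev(g(t))\le\delta/2+C\varepsilon\le 3\delta/4\qquad(2\tau\le t<T^*)
\]
when $\varepsilon$ is small. Hence $T^*=\infty$. Since $\partial_tg=-2E$, the flow converges exponentially fast in every $C^l$ to an Einstein metric $g_\infty$ with $\abs{g_\infty-g}_g\le C\varepsilon$.
\end{proof}

The proof also shows that $\dev(g_\infty)\le\delta$, where $\delta$ may be prescribed. Moreover $g_\infty$ has finite volume if $g$ does. So Theorems \ref{thm:second} and \ref{thm:third} follow from the next gap theorem.

\begin{thm}\label{thm:gap}
There is $\delta(n)>0$ with the following property. Let $(M,g)$ be a complete Einstein manifold with $\dev(g)\le\delta$. Assume either that $S$ is as in Theorem \ref{thm:second}, or that $S$ is as in Theorem \ref{thm:third} and $M$ has finite volume. Then $g$ is locally isometric to $S$.
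\end{thm}

\begin{proof}
If $\nabla\Rm\equiv0$, then $W\equiv0$ by \eqref{eqn:W}, and $g$ is locally isometric to $S$ by Cartan's theorem. So if the theorem is false, there are such manifolds $(M_j,g_j)$ with $\dev(g_j)\to0$ and $\nabla\Rm_j\not\equiv0$. Let $P_j$ be their bundles of adapted frames.

All derivatives of the curvature are uniformly bounded, since the metrics are Einstein. By Lemma \ref{lem:chart},
\begin{equation}\label{eqn:uniform}
\Phi_x^*g_j\to g_S\quad\text{in }C^\infty_{loc}(S),\ \text{uniformly in }x\in P_j .
\end{equation}
For $x\in P_j$ and $r\geq 1$ put
\[
m_r(x)^2=\int_{\{X\in\fp:\ \abs X\le r+1\}}\abs{\nabla\Rm_j}^2(\exp xX)\,dX .
\]
On an Einstein manifold, $\nabla\Rm$ solves a linear elliptic system $\Delta\nabla\Rm=\Rm*\nabla\Rm$. Apply the interior estimates in the chart $\Phi_x$, and then \eqref{eqn:W} and Lemma \ref{lem:chart}. For $j$ large depending on $r$ and $l$, we obtain
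\begin{equation}\label{eqn:linear}
\norm{\Phi_x^*\nabla\Rm_j}_{C^l(B_r)}+\norm{\Phi_x^*g_j-g_S}_{C^l(B_r)}\le C_{r,l}\,m_r(x).
\end{equation}

\medskip
\emph{Case 1: $S$ is as in Theorem \ref{thm:second}.} Let $\delta_j=\sup\abs{\nabla\Rm_j}$, and choose $x_j\in P_j$ at a point where $\abs{\nabla\Rm_j}\ge\delta_j/2$. By \eqref{eqn:linear}, a subsequence of
\[
h_j=\delta_j^{-1}(\Phi_{x_j}^*g_j-g_S)
\]
converges in $C^\infty_{loc}$. The limit $h$ is an infinitesimal Einstein deformation, and
\[
Dh=\lim\delta_j^{-1}\Phi_{x_j}^*\nabla\Rm_j .
\]
In particular $Dh\ne0$. Using \eqref{eqn:linear} with $r=1$ at every point, we have $\sup\abs{\nabla^l\Rm_j}\le C_l\delta_j$ for $l\ge1$. Hence $Dh$ is in $\mathcal B$. This contradicts Propositions \ref{prop:liouville} and \ref{prop:vanish}(a).

\medskip
\emph{Case 2: $S$ is as in Theorem \ref{thm:third} and $M_j$ has finite volume.} Now we linearize at all base points simultaneously. Give $P_j$ the measure defined by $\eta$, which projects to a constant multiple of the volume of $M_j$. Let $\delta_j=\norm{\nabla\Rm_j}_{L^2(P_j)}\in(0,\infty)$. The geodesic flow preserves the Liouville measure, so
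\begin{equation}\label{eqn:L2}
\norm{m_r}_{L^2(P_j)}\le C_r\delta_j .
\end{equation}
Define $h_{j,x}=\delta_j^{-1}(\Phi_x^*g_j-g_S)$. We regard this family as a single tensor $h_j$ on $S$ with values in the Hilbert space $L^2(P_j)$. By \eqref{eqn:linear} and \eqref{eqn:L2}, the sequence $h_j$ is bounded in $C^\infty_{loc}$. It therefore defines a smooth tensor $h$ with values in an ultraproduct $\mathcal H$ of these Hilbert spaces.

Expand $\Ric+(n-1)g$ and $\nabla\Rm$ for the metric $\Phi_x^*g_j$ about $g_S$, and divide by $\delta_j$. By \eqref{eqn:uniform} and \eqref{eqn:linear}, the nonlinear terms on $B_r$ are bounded by $o(1)\,m_r(x)/\delta_j$, with $o(1)$ uniform in $x$. Terms of this size tend to zero in $L^2(P_j)$, and we call them negligible. It follows that $h$ solves the linearized Einstein equation. It also follows that $u=Dh$, viewed as a function on $G$, has norm one at the identity $e$. Let $u_a:G\to\mathcal H$ be its components. We claim that
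\begin{equation}\label{eqn:invariant}
\langle u_a(\gamma\gamma_1),u_b(\gamma\gamma_2)\rangle=\langle u_a(\gamma_1),u_b(\gamma_2)\rangle\qquad(\gamma,\gamma_1,\gamma_2\in G).
\end{equation}

Write $\gamma=\exp(X)k$ with $X\in\fp$ and $k\in K$. For $x\in P_j$, let $x\cdot\gamma$ be obtained by following the complete vector field $\eta^{-1}(X)$ for unit time and then acting by $k$. By \eqref{eqn:cartan} and \eqref{eqn:nablaR}, the structure functions of $\eta$ converge uniformly to the structure constants of $\fg$. Since $\fg$ is unimodular, the diffeomorphism $x\mapsto x\cdot\gamma$ of $P_j$ has Jacobian $1+o(1)$.

The pair $(P_j,\eta)$ is constructed locally from the metric. By \eqref{eqn:uniform}, its component through $x$ converges in the chart $\Phi_x$ to $G$ with the Maurer--Cartan form. So in this chart the frame $(x\cdot\gamma)\cdot\gamma_1$ converges to $\gamma\gamma_1$, uniformly in $x$. Let $f_{j,a}$ be the components of $\delta_j^{-1}\nabla\Rm_j$, as functions on $P_j$. By the $C^1$ bound in \eqref{eqn:linear},
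\[
(Dh_{j,x})_a(\gamma\gamma_1)-f_{j,a}\big((x\cdot\gamma)\cdot\gamma_1\big)
\]
is negligible. After the substitution $y=x\cdot\gamma$, the left side of \eqref{eqn:invariant} is thus the ultralimit of
\[
\int_{P_j}f_{j,a}(y\cdot\gamma_1)\,f_{j,b}(y\cdot\gamma_2)\,dy .
\]
This does not depend on $\gamma$, and the claim is proved.

By \eqref{eqn:invariant}, the rule $\pi(\gamma)u_a(\gamma_1)=u_a(\gamma\gamma_1)$ defines a continuous unitary representation of $G$ on the closed span of the vectors $u_a(\gamma_1)$. The vectors $u_a(e)$ are smooth and $K$-finite. Let $U$ be the $(\fg,K)$-module which they generate.

For any $w\in\mathcal H$, the tensor $h_w=\langle h,w\rangle$ is an infinitesimal Einstein deformation. The components of $Dh_w$ are the functions $\langle\pi(\cdot)u_a(e),w\rangle$, which lie in $\mathcal B$. Proposition \ref{prop:liouville}(a), applied for all $w$, shows that $\mathcal I$ annihilates $U$. So $U$ is a unitary Harish-Chandra module. It is therefore semisimple, and its quotient $V(h_w)$ is unitary as well. By Propositions \ref{prop:vanish}(b) and \ref{prop:liouville}(b), $Dh_w=0$ for every $w$. This contradicts $u(e)\ne0$.
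\end{proof}

\section{Appendix: Counterexamples}

We give three examples which limit possible extensions of the theorems.

\medskip
\noindent\emph{Real and complex hyperbolic models.} Let $n\ge3$, and consider on $\mathbb R^n$ the metric
\[
g=dr^2+\sum_{i=1}^{n-1}e^{2a_ir}dx_i^2,\qquad\sum a_i^2=n-1 .
\]
If $a$ is close to $(1,\dots,1)$ but different from it, then $g$ is as pinched to the hyperbolic space as we like, and it is not Einstein. The tensor $E$ is diagonal, with $E_{rr}=0$ and $E_{ii}=(n-1-a_i\sum_ja_j)g_{ii}$. So the flow only rescales the coordinates $x_i$, and every $g(t)$ is isometric to $g$. Thus Theorem \ref{thm:first} fails.

Complex hyperbolic space is the extension of a Heisenberg group by a symmetric derivation. Replace this derivation by a nearby symmetric one which is not proportional to it. By Lauret \cite{La}, the suitably normalized extension is a non-Einstein soliton with $\Ric=-(n-1)I+D_0$, where $D_0$ is a derivation. Again the flow moves only by diffeomorphisms.

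\medskip
\noindent\emph{Complete manifolds in rank two.} Heber \cite{He} found homogeneous Einstein deformations of the Cayley plane and of most quaternionic hyperbolic spaces. The following is an example of the same kind. The space $S=SL(3,\mathbb H)/Sp(3)$ is a solvable group with a left invariant metric. Its Lie algebra is the orthogonal sum $\fa\oplus V_1\oplus V_2\oplus V_3$, where the root spaces $V_i$ are copies of the quaternions. The only nonzero bracket between them is $V_1\times V_2\to V_3$, and it is a multiple of the quaternion product.

Index the standard orthonormal basis of each $V_i$ by the group $(\mathbb Z/2)^2$, so that this bracket is $[e_a,e_b]=\pm\kappa\, e_{a+b}$. Choose distinct nontrivial characters $\chi,\chi'$ of this group. For $\abs s<1$, keep the metric and the action of $\fa$, and set
\[
[e_a,e_b]_s=\pm\kappa\,c_{ab}\,e_{a+b},\qquad c_{ab}=\big(1+s\chi(a)\chi'(b)\big)^{1/2}.
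\]
The Jacobi identity still holds. Any two of the indices $a$, $b$, $a+b$ determine the third. So, by the formula for the Ricci tensor of a left invariant metric, $\Ric$ depends on the $c_{ab}$ only through the sums of $c_{ab}^2$ with one of these indices fixed. All these sums equal $4$, and hence all the metrics are Einstein. They are arbitrarily pinched to $S$ for small $s$.

Isometric completely solvable groups have isometrically isomorphic Lie algebras \cite{Al}. Such an isomorphism preserves $\fa$ and the pair $\{V_1,V_2\}$. For $s\ne0$ the length of $[X,Y]_s$ is not constant on unit vectors $X\in V_1$, $Y\in V_2$, so the metric is not isometric to $g_S$. Thus Theorem \ref{thm:second} does not extend to rank two, and finite volume is needed in Theorem \ref{thm:third}.

\medskip
\noindent\emph{Pinching of the Ricci curvature alone.} Smallness of $E$ does not by itself imply that an Einstein metric exists, even on a closed manifold with a fixed curvature bound. The complement of a closed ball in $\C P^2$ carries a Taub-bolt Einstein metric \cite{PP}. Near infinity it has the form $dr^2+\sum_{i=1}^3f_i(r)^2\sigma_i^2$, where the $\sigma_i$ are an invariant orthonormal coframe of the unit sphere $S^3$. The functions $\log f_i-r$ tend to constants, and their derivatives tend to zero.

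Interpolate slowly from $\log f_i$ to $\log\sinh r$ over $\ell\le r\le2\ell$. The sectional curvatures in this region tend to $-1$ as $\ell\to\infty$. By residual finiteness there is a closed oriented hyperbolic four-manifold $X$ with an embedded ball of radius $3\ell$. Gluing into this ball gives metrics on $M=X\#\C P^2$ with uniformly bounded curvature and with $\sup\abs E\to0$ as $\ell\to\infty$.

The manifold $M$ has no Einstein metric of any sign, by the argument of Sambusetti \cite{Sa}. Since $\pi_1(M)$ has exponential growth, such a metric could be scaled to have $\Ric=-3g$. Then $\operatorname{Vol}(M)\ge\operatorname{Vol}(X)$ by \cite{BCG}. The Gauss--Bonnet and signature formulas would give the contradiction
\[
2\chi(X)-1=2\chi(M)-3\operatorname{sign}(M)\ge\frac3{2\pi^2}\operatorname{Vol}(M)\ge\frac3{2\pi^2}\operatorname{Vol}(X)=2\chi(X).
\]

\end{document}
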